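\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cj}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A nonlinear Fourier transform for the Szeg\H{o} equation on the line]
{A nonlinear Fourier transform for the Szeg\H{o} equation on the real line and applications}
\author{Claude}
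\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse spectral problem attached to the cubic Szeg\H{o} equation
\[ i\partial_t u=\Pi(|u|^2u) \]
on the real line, for all data in the energy space and for a class of rougher data whose Hankel operator may have any spectral type. The spectral data are a phase function and a finite measure on a half-plane. We determine exactly which measures occur, and we recover $u$ from a linear integral equation. The flow fixes the measure and moves the phase linearly in time.

As a first application, we extend Pocovnicu's action-angle coordinates from rational functions to generic data in $H^{1/2}$, a question she left open. The isospectral sets are cylinders $\T^\infty\times\R^\infty$, and each of them is stable. As a second application, we characterize the finite or infinite trains of solitons and breathers that are asymptotic states. Each comes from exactly one solution, and the scattering is trivial.
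\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cubic Szeg\H{o} equation}
G\'erard and Grellier \cite{GG1} proposed the cubic Szeg\H{o} equation as a model for nonlinear Schr\"odinger equations in geometries where dispersion is lost. Its version on the line, first studied by Pocovnicu \cite{P1,P2}, is
\begin{equation}\label{szego}
i\partial_t u=\Pi(|u|^2u),\qquad (t,x)\in\R\times\R .
\end{equation}
Here $\Pi$ is the orthogonal projector from $L^2(\R)$ onto the Hardy space $L^2_+$ of functions whose Fourier transform $\hat f(\xi)=\int e^{-ix\xi}f(x)dx$ vanishes for $\xi<0$. We identify such functions with their holomorphic extensions to $\C_+=\{\Im z>0\}$. We write $(f,g)=\int f\bar g$ and $\|f\|^2=(f,f)$. The energy space $H^{1/2}_+$ has the norm
\[
\|u\|_{H^{1/2}}^2=\|u\|^2+\|u\|_{\dot H^{1/2}}^2,\qquad
\|u\|_{\dot H^{1/2}}^2=\frac1{2\pi}\int_0^\infty\xi|\hat u(\xi)|^2d\xi .
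\]
Equation \eqref{szego} is globally well-posed in $H^{1/2}_+$ \cite{P1}. For each $t$, its flow map extends to a continuous map of $L^2_+$ \cite[Theorem 1.1]{GP2}. Solutions with data in $L^2_+$ are understood in this sense.

The equation has a Lax pair, whose Lax operator is the Hankel operator
\[ H_uf=\Pi(u\bar f). \]
This operator is antilinear and satisfies $(H_uf,g)=(H_ug,f)$. When it is bounded, $H_u^2$ is linear and nonnegative, and we put $|H_u|=(H_u^2)^{1/2}$. For $u\in L^2_+$, the operator $H_u$ is bounded exactly when $u\in BMO$ \cite{Peller}. It is Hilbert--Schmidt exactly when $u\in H^{1/2}_+$, and then
\begin{equation}\label{HS}
\|u\|_{\dot H^{1/2}}^2=2\pi\operatorname{Tr}H_u^2 .
\end{equation}

To integrate \eqref{szego}, one has to find spectral data that determine $u$, evolve simply, and range over a known set. On the circle this was done for all compact Hankel operators in \cite{GG2,GG3}, by means of the spectrum of a second, shifted, Hankel operator. On the line the spectral data are of a different kind, and the problem has been solved only for rational functions. Pocovnicu \cite{P2} treated simple eigenvalues and obtained generalized action-angle coordinates. G\'erard and Pushnitski \cite{GP1} treated multiple eigenvalues. The extension to non-rational functions was left open in \cite{P2}, where the lack of compactness is named as a main obstacle. This extension is the subject of the present paper.

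\subsection{Main results}
We first describe the class of symbols that we consider.

\begin{definition}
A \emph{phase} is a function $\phi\in C^\infty((0,\infty),\R)$. Nothing is assumed about its behavior at $0$. Given a phase, we set
\[
a(\ld)=\ld e^{i\phi(\ld)},\quad a(0)=0,\qquad
C(\ld,\ld')=\frac{a(\ld)-a(\ld')}{\ld^2-\ld'^2},\quad C(\ld,\ld)=\frac{a'(\ld)}{2\ld}.
\]
We denote by $\D_\phi$ the set of $u\in L^2_+$ such that $H_u$ is bounded and
\[ H_uu=a(|H_u|)u . \]
\end{definition}

These classes cover the energy space.

\begin{proposition}\label{prop:cover}
If $u\in L^2_+$ and $H_u$ is compact, in particular if $u\in H^{1/2}_+$, then $u\in\D_\phi$ for some phase $\phi$.
\end{proposition}

The spectral data will come from a position operator that commutes with $H_u^2$. The usual substitute for multiplication by $x$ on $L^2_+$ is the operator $G$ given by
\[
D(G)=\{f\in L^2_+:\ \hat f\in H^1(0,\infty)\},\qquad \widehat{Gf}=i\hat f'\ \text{ on }(0,\infty).
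\]
It does not commute with $H_u^2$, and we correct it as follows. Let $u\in\D_\phi$, and define a measure $\rho$ by $(g(|H_u|)u,u)=2\pi\int g\,d\rho$. Call $f$ \emph{localized} if $f=\chi(|H_u|)f$ for some $\chi\in C_c^\infty(0,\infty)$. The orthogonal projection of such an $f$ on the cyclic subspace of $u$ for $|H_u|$ has the form $g(|H_u|)u$, with $g\in L^2(\rho)$. We set
\begin{equation}\label{defK}
Kf=\tilde g(|H_u|)u,\qquad
\tilde g(\ld)=-i\int C(\ld,\ld')\frac{g(\ld')}{a(\ld')}\,d\rho(\ld').
\end{equation}
We show in Section 2 that $G-K$, defined on the localized elements of $D(G)$, is essentially self-adjoint in $\Hc_u=\cj{\operatorname{Ran}H_u}$. Its closure $M$ commutes with $|H_u|$.

\begin{definition}
The \emph{measure} of $u\in\D_\phi$ is the measure $\mu$ on $(0,\infty)\times\R$ such that
\[ \big(F(|H_u|,M)u,u\big)=2\pi\int F(\ld,\gamma)\,d\mu(\ld,\gamma) \]
for all bounded Borel functions $F$. A finite positive measure on $(0,\infty)\times\R$ is \emph{admissible} if $\ld$ is bounded on its support and its image under $(\ld,\gamma)\mapsto\gamma$ is singular with respect to the Lebesgue measure.
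\end{definition}

\begin{theorem}[Nonlinear Fourier transform]\label{thm:main}
For every phase $\phi$, the map $u\mapsto\mu$ is a bijection from $\D_\phi$ onto the set of admissible measures. Its inverse is given by
\begin{equation}\label{inverse}
u(z)=\int e_z\,d\mu,\qquad z\in\C_+,
\end{equation}
where $e_z$ is the unique solution in $L^1(\mu)$ of the linear equation
\begin{equation}\label{GLM}
-ia(\ld)(z-\gamma)\,e_z(\ld,\gamma)+\int C(\ld,\ld')\,e_z(\ld',\gamma')\,d\mu(\ld',\gamma')=1 .
\end{equation}
Moreover $\|u\|^2=2\pi\int d\mu$, and the restriction of $|H_u|$ to $\Hc_u$ is unitarily equivalent to multiplication by $\ld$ on $L^2(\mu)$.
\end{theorem}

Thus $H_u$ has finite rank when $\mu$ has finite support. It is compact exactly when $\mu$ has finite support in each set $\{\ld\geq\eta\}$, $\eta>0$. By \eqref{HS}, $u\in H^{1/2}_+$ exactly when $\mu$ is purely atomic and the sum of $\ld^2$ over its atoms is finite. The singularity condition is automatic in these cases. In general $|H_u|$ may have eigenvalues of infinite multiplicity, and absolutely continuous or singular continuous spectrum.

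\begin{theorem}[Evolution of the spectral data]\label{thm:flow}
Let $u_0\in\D_\phi$ have measure $\mu$, and put $\phi_t(\ld)=\phi(\ld)+t\ld^2$. For every $t\in\R$, the solution $u(t)$ of \eqref{szego} is the element of $\D_{\phi_t}$ whose measure is $\mu$.
\end{theorem}

\begin{remark}
For finite rank, Theorem \ref{thm:main} is the inverse theorem of \cite{P2,GP1} in other variables. Systems theory has long been used to construct some Hankel operator with a given spectrum \cite{Ober,MPT}, and to recover a trace class Hankel operator from its truncated realizations \cite{GCP}. For non-compact operators, the closest works are \cite{GPT} and \cite{PT}. The first concerns the circle and simple spectrum, and shows that the spectral map is injective but not onto its natural target. The second solves an inverse problem for positive Hankel operators on the half-line. Bounded positive operators with symbol in $L^2_+$ give examples in $\D_0$.

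We do not treat arbitrary $u\in L^2_+$. Some regularity of the phase is necessary for the statement as it stands: existence can fail when the phases oscillate near a positive value of $\ld$ (Proposition \ref{prop:sharp}).
\end{remark}

We now return to the energy space. For $1\leq N\leq\infty$, let $\Sc_N$ be the set of $u\in H^{1/2}_+$ such that $H_u^2$ has exactly $N$ positive eigenvalues $\ld_1^2>\ld_2^2>\dots$, all of them simple. Throughout, $j\le N$ means that $j$ is a positive integer not exceeding $N$. Let $u_j$ be the projection of $u$ on the $j$-th eigenspace. We will see that $u_j\neq0$, and that the relations
\begin{equation}\label{coord}
\|u_j\|^2=2\pi c_j,\qquad H_uu_j=a_ju_j,\quad a_j=\ld_je^{i\theta_j},\qquad
\gamma_j=\frac{\Re(Gu_j,u_j)}{\|u_j\|^2}
\end{equation}
define $c_j>0$, $\theta_j\in\T$ and $\gamma_j\in\R$. For finite $N$, the quantities $(4\pi c_j,4\pi\ld_j^2,\theta_j,\gamma_j)$ are the symplectic coordinates of \cite{P2}. For $N=1$ one finds the soliton profile
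\[ u(x)=\frac{ic/a}{x-\gamma+ic/(2\ld^2)}, \]
which has speed $c$ and frequency $\ld^2$.

Let $\Omega_N$ be the set of all $(c_j,\ld_j,\theta_j,\gamma_j)_{j\leq N}$ such that $c\in\ell^1$ is positive, $\ld\in\ell^2$ is positive and strictly decreasing, $\theta\in\T^N$ and $\gamma\in\R^N$. We use the norm topologies for $c$ and $\ld$, and the product topologies for $\theta$ and $\gamma$. The positions $\gamma_j$ are subject to no growth condition.

\begin{theorem}[Action-angle coordinates in the energy space]\label{thm:aa}
The set $\Sc_\infty$ is a dense $G_\delta$ subset of $H^{1/2}_+$. For every $N\le\infty$, the map $u\mapsto(c,\ld,\theta,\gamma)$ is a homeomorphism from $\Sc_N$ onto $\Omega_N$. It transforms \eqref{szego} into
\begin{equation}\label{linear}
\dot c_j=0,\qquad\dot\ld_j=0,\qquad\dot\theta_j=\ld_j^2,\qquad\dot\gamma_j=c_j .
\end{equation}
If $u$ is a solution in $\Sc_\infty$ and $u^{(n)}$ is the rational solution obtained by keeping the coordinates with $j\leq n$, then
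\begin{equation}\label{uniform}
\lim_{n\to\infty}\ \sup_{t\in\R}\|u(t)-u^{(n)}(t)\|_{H^{1/2}}=0 .
\end{equation}
\end{theorem}

For $u_0\in\Sc_N$, let $TC(u_0)$ be the set of $u\in\Sc_N$ with the same actions $(c,\ld)$ as $u_0$. By Theorem \ref{thm:aa}, it is an invariant set homeomorphic to $\T^N\times\R^N$. For finite $N$ it is a manifold of multi-solitons.

\begin{theorem}[Stability of the toroidal cylinders]\label{thm:stab}
Let $u_0\in\Sc_N$, with $N\leq\infty$. For every $\eps>0$ there is $\delta>0$ such that every solution $v$ in $H^{1/2}_+$ satisfies
\[
\operatorname{dist}_{H^{1/2}}\big(v(0),TC(u_0)\big)<\delta
\quad\Longrightarrow\quad
\sup_{t\in\R}\operatorname{dist}_{H^{1/2}}\big(v(t),TC(u_0)\big)\le\eps .
\]
\end{theorem}

This is false in $H^s$ for $0\leq s<1/2$, even for one soliton (Remark \ref{rem:unstable}). Our last main result concerns scattering.

\begin{definition}
A \emph{traveling breather} of speed $c$ is a solution in $\Sc_N$, $N<\infty$, with $c_1=\dots=c_N=c$. By Theorem \ref{thm:aa}, it is quasi-periodic in the frame moving with speed $c$. Solitons are the case $N=1$.

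A \emph{train} is a nonempty, finite or countable, family $(B_\ell)$ of traveling breathers with distinct speeds and $\sum_\ell\|B_\ell\|^2_{H^{1/2}}<\infty$. A solution $u$ in $H^{1/2}_+$ is \emph{asymptotic} to the train at $\pm\infty$ if
\[
\lim_{L\to\infty}\ \limsup_{t\to\pm\infty}\Big\|u(t)-\sum_{\ell\leq L}B_\ell(t)\Big\|_{H^{1/2}}=0 .
\]
\end{definition}

\begin{theorem}[Classification of the asymptotic states]\label{thm:scat}
There is a solution asymptotic at $+\infty$ to a given train $(B_\ell)$ if and only if no two of the operators $H_{B_\ell}^2$ have a positive eigenvalue in common. This solution is unique, and it is asymptotic to the same train at $-\infty$. The solutions obtained in this way are exactly those with data in $\bigcup_{N\leq\infty}\Sc_N$.
\end{theorem}

In particular, any sequence of solitons with distinct speeds, distinct frequencies and square summable $H^{1/2}$ norms is realized by exactly one solution. The infinitely many collisions produce no shift of position or phase.

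\begin{remark}
Soliton resolution was proved in \cite{P2} for strongly generic rational data. G\'erard and Grellier \cite{GG4} have recently studied the long time behavior of data in $H^{1/2}_+$. They obtain resolution into traveling breathers and, generically, into solitons. The resolution of a given solution is therefore their result, although our proof recovers it. The point of Theorem \ref{thm:scat} is the converse: the list of asymptotic states, and the uniqueness of the solution behind each of them.
\end{remark}

The question of reading decay and regularity on the spectral data is also raised in \cite{P2}. Proposition \ref{prop:decay} characterizes the conditions $xu\in BMO$ and $xu\in\dot H^{1/2}$. We have no such characterization of $H^s$ for $s>1/2$.

\subsection{Structure of the paper}
In Section 2 we construct $M$ and derive \eqref{GLM}. As in \cite{P2,GP1}, the starting point is that $[G,H_u^2]$ has rank at most two. We prove the singularity condition by trace class scattering theory. The idea that absolutely continuous spectrum obstructs the inverse problem comes from \cite{GPT}.

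In Section 3 we prove Theorem \ref{thm:main}. Everything rests on one quadratic identity, satisfied by every integrable solution of \eqref{GLM}. Applied to the homogeneous equation, it gives uniqueness. For existence we take a weak limit of rational symbols. We then evaluate the identity as $z$ tends to the real axis and as $z\to i\infty$, and find that no mass has been lost. This argument replaces compactness.

In Section 4 we prove Theorem \ref{thm:flow}. In Section 5 we show that the modes whose positions go to infinity decouple from the others, and we deduce Theorems \ref{thm:aa} and \ref{thm:stab}. Theorem \ref{thm:scat} is proved in Section 6. Section 7 contains Propositions \ref{prop:decay} and \ref{prop:sharp}.

\section{The position operator and the direct spectral problem}

For $f\in D(G)$ we put $I(f)=\hat f(0^+)$. The operator $G$ is closed, and $G^*$ is its restriction to the kernel of $I$. Integration by parts in $\xi$ gives, for $f,g\in D(G)$,
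\begin{align}
Gf(z)&=zf(z)+\frac{I(f)}{2\pi i},\label{Gz}\\
(Gf,g)-(f,Gg)&=\frac1{2\pi i}I(f)\cj{I(g)}.\label{green}
\end{align}
We also use the bound $|f(z)|^2\leq\|f\|^2/(4\pi\Im z)$, valid on $L^2_+$.

The kernel $C$ is smooth and symmetric on $(0,\infty)^2$. Since $|a(\ld)|=\ld$,
\begin{equation}\label{Cid}
\cj{a(\ld)}\,C(\ld,\ld')+a(\ld')\,\cj{C(\ld,\ld')}=1,\qquad
|C(\ld,\ld')|\leq\frac1{|\ld-\ld'|}.
\end{equation}
Fix $0<\eta<\Lambda$. All the derivatives of $C$ in $\ld$ are bounded on $[\eta/2,2\Lambda]\times(0,\Lambda]$. Multiplying by a cutoff in $\ld$ and expanding in a Fourier series, we obtain on $[\eta,\Lambda]\times(0,\Lambda]$
\begin{equation}\label{series}
C(\ld,\ld')=\sum_m\alpha_m(\ld)g_m(\ld'),\qquad|\alpha_m|=1,\quad\sum_m\|g_m\|_\infty<\infty,
\end{equation}
with continuous functions $\alpha_m$ and $g_m$.

In the rest of this section, $u\in L^2_+$ and $H=H_u$ is bounded.

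\begin{lemma}\label{lem:comm}
We have $u\in\Hc_u$. The operator $H^2$ preserves $D(G)$, and for $f\in D(G)$
\begin{equation}\label{comm}
I(H^2f)=(f,Hu),\qquad[G,H^2]f=\frac i{2\pi}\big(I(f)Hu-(f,u)u\big).
\end{equation}
For $\chi\in C_c^\infty(0,\infty)$, the operator $\chi(|H|)$ preserves $D(G)$, and
\begin{equation}\label{commchi}
\big\|[G,\chi(|H|)]f\big\|\leq C_\chi\big(\|f\|+|I(f)|\big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\widehat{Hf}(\xi)=\frac1{2\pi}\int_0^\infty\hat u(\xi+\zeta)\cj{\hat f(\zeta)}d\zeta$ is continuous on $[0,\infty)$, with value $(u,f)$ at $0$. Hence $u\perp\ker H$, that is, $u\in\Hc_u$. Replacing $f$ by $Hf$ gives the value $(f,Hu)$ for $\widehat{H^2f}$ at $0$.

On the Fourier side, $H^2$ has the kernel
\[ k(\xi,\zeta)=\frac1{4\pi^2}\int_0^\infty\hat u(\xi+s)\cj{\hat u(\zeta+s)}\,ds . \]
It is continuous, $k(\xi,0)=\frac1{2\pi}\widehat{Hu}(\xi)$, and $(\partial_\xi+\partial_\zeta)k=-\frac1{4\pi^2}\hat u(\xi)\cj{\hat u(\zeta)}$. Let $\hat f\in C_c^\infty([0,\infty))$. An integration by parts in $\zeta$ gives the commutator formula in the sense of distributions in $\xi>0$, first for smooth compactly supported $\hat u$, and then for every $u\in L^2_+$ by continuity. In particular $H^2f\in D(G)$. Such $f$ form a core for $G$, so \eqref{comm} follows.

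Thus $H^2$ is bounded on $D(G)$ for the graph norm, and so is $e^{itH^2}$. By the first formula in \eqref{comm}, $|I(e^{itH^2}f)|\leq|I(f)|+|t|\,\|Hu\|\,\|f\|$. Duhamel's formula and the second formula in \eqref{comm} then give
\[ \big\|[G,e^{itH^2}]f\big\|\leq C_u(1+t^2)\big(\|f\|+|I(f)|\big). \]
Finally, $\chi(|H|)=\int\psi(t)e^{itH^2}dt$ for a Schwartz function $\psi$. Applied to $f\in D(G)$, this integral converges in $D(G)$, and \eqref{commchi} follows.
\end{proof}

\begin{lemma}\label{lem:isolated}
Let $\ld_j>0$ be an isolated point of the spectrum of $|H|$, let $P_j$ be its eigenprojection, and suppose that $u_j=P_ju\neq0$. Then $Hu_j=a_ju_j$ with $|a_j|=\ld_j$. If $\ld_j$ is simple, then $u_j\in D(G)$. In that case, with the notation \eqref{coord}, $I(u_j)=2\pi c_j/a_j$ and
\begin{equation}\label{Guj}
Gu_j=\Big(\gamma_j-\frac{ic_j}{2\ld_j^2}\Big)u_j+ic_j(\ld_j^2-H^2)^{-1}(1-P_j)\Big(\frac{Hu}{a_j}-u\Big).
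\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comm}, $P_jD(G)$ is contained in $D(G)$, and it is dense in the eigenspace. For $f\in P_jD(G)$, formula \eqref{comm} reads
\begin{equation}\label{eigen}
(\ld_j^2-H^2)Gf=\frac i{2\pi}\big(I(f)Hu-(f,u_j)u\big).
\end{equation}
Applying $P_j$, which commutes with $H$, we get $I(f)Hu_j=(f,u_j)u_j$. Hence $Hu_j=a_ju_j$ and $I(f)=(f,u_j)/a_j$. Since $\|Hu_j\|=\ld_j\|u_j\|$, we have $|a_j|=\ld_j$.

If the eigenvalue is simple, we may take $f=u_j$. Then \eqref{eigen} gives $(1-P_j)Gu_j$, and \eqref{green} gives $\Im(Gu_j,u_j)=-\pi c_j^2/\ld_j^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
We may assume $u\ne0$. Let $\ld_1>\ld_2>\dots$ be the distinct positive eigenvalues of $|H|$. By the two lemmas, $u=\sum u_j$ and $Hu_j=\ld_je^{i\theta_j}u_j$ for some real $\theta_j$. So any phase with $\phi(\ld_j)=\theta_j$ will do.

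For later use we fix one choice. Take a smooth step function on $[0,1]$ that is constant near both endpoints. Let $\phi$ pass from $\theta_{j+1}$ to $\theta_j$ on $[\ld_{j+1},\min(\ld_j,2\ld_{j+1})]$ by a rescaled copy of this step, and let it be locally constant elsewhere, with $\phi(\ld_1)=\theta_1$. We call this a \emph{standard phase} for $u$. It satisfies $\phi'(\ld_j)=0$.
\end{proof}

From now on $u\in\D_\phi$. Let $D_0$ be the space of localized elements of $D(G)$. It is dense in $\Hc_u$ by Lemma \ref{lem:comm}. Writing $f=H^2(H^{-2}f)$ in \eqref{comm}, we find
\begin{equation}\label{Iloc}
I(f)=\big(a(|H|)^{-1}f,u\big),\qquad f\in D_0 .
\end{equation}
By \eqref{series} and the symmetry of $C$, the operator $K\chi(|H|)$ is of trace class for every $\chi\in C_c^\infty(0,\infty)$.

\begin{proposition}\label{prop:M}
The operator $M_0=G-K$ with domain $D_0$ is essentially self-adjoint in $\Hc_u$. Its closure $M$ commutes with $H^2$. Every localized element of $D(M)$ belongs to $D_0$.
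\end{proposition}

\begin{proof}
Let $f\in D_0$, and let $g$ be as in \eqref{defK}. By \eqref{Iloc}, $I(f)=2\pi\int (g/a)\,d\rho$. The vector $[K,H^2]f$ is obtained by applying to $u$ the following function of $\ld=|H|$:
\[
i\int\big(a(\ld)-a(\ld')\big)\frac{g(\ld')}{a(\ld')}d\rho(\ld')=\frac i{2\pi}\big(a(\ld)I(f)-(f,u)\big).
\]
Hence $[K,H^2]=[G,H^2]$ on $D_0$. The first identity in \eqref{Cid} can be written
\begin{equation}\label{Cid2}
\frac{C(\ld,\ld')}{a(\ld')}+\frac{\cj{C(\ld,\ld')}}{\cj{a(\ld)}}=\frac1{a(\ld')\cj{a(\ld)}} .
\end{equation}
It shows that $K$ satisfies the same relation \eqref{green} as $G$. So $M_0$ is symmetric and $M_0H^2=H^2M_0$.

For $\eta>0$, the elements of $D(G)$ with $|H|$-spectrum in $[\eta,\infty)$ form a closed subspace of $D(G)$. The operator $H^2$ is bounded on it, and $M_0$ is bounded from it to $L^2_+$. Therefore $M_0$ commutes with $e^{itH^2}$, and then with $\chi(|H|)$ for $\chi\in C_c^\infty(0,\infty)$. In particular, $M_0$ takes values in $\Hc_u$.

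Let $f\in D(M_0^*)$ and $J=\chi(|H|)$, with $\chi$ real. For $h\in D(G^*)$ we have $I(h)=0$, so \eqref{commchi} yields
\[ (G^*h,Jf)=(GJh,f)+O(\|h\|)=(M_0Jh,f)+O(\|h\|)=O(\|h\|). \]
Thus $Jf\in D(G^{**})=D(G)$. Hence $Jf\in D_0$ and $M_0Jf=JM_0^*f$. Letting $\chi$ increase to $1$, we conclude that $f\in D(M)$.
\end{proof}

By the definition of $\mu$, the map $V:F\mapsto F(|H|,M)u$ satisfies $\|VF\|^2=2\pi\int|F|^2d\mu$. So for each $z\in\C_+$ there is $e_z\in L^2(\mu)$ such that
\begin{equation}\label{ez}
(VF)(z)=\int Fe_z\,d\mu\quad(F\in L^2(\mu)),\qquad
\int|e_z|^2d\mu\leq\frac1{2\Im z}.
\end{equation}
Taking $F=1$ gives \eqref{inverse}.

\begin{proposition}\label{prop:direct}
The range of $V$ is $\Hc_u$, and $e_z$ solves \eqref{GLM}.
\end{proposition}

\begin{proof}
For a localized $f\in D(M)$, Proposition \ref{prop:M} and \eqref{Gz} give
\begin{equation}\label{eval}
\big((z-M)f\big)(z)=Kf(z)-\frac{I(f)}{2\pi i}.
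\end{equation}
Let $h$ be localized and orthogonal to the range of $V$. Then the same holds for $f=(z-M)^{-1}h$, so that $Kf=0$ and $I(f)=0$. Thus $h(z)=0$ for every $z$. Since the range of $V$ is closed and reduces $|H|$, it equals $\Hc_u$.

Now take $f=VF$ in \eqref{eval}, with $F$ bounded and compactly supported. We obtain
\[
\int(z-\gamma)Fe_z\,d\mu=\int\frac{iF(\ld,\gamma)}{a(\ld)}\Big(1-\int C(\ld,\ld')e_z(\ld',\gamma')\,d\mu(\ld',\gamma')\Big)d\mu(\ld,\gamma),
\]
which is \eqref{GLM}.
\end{proof}

To show that $\mu$ is admissible, we use Pearson's theorem \cite[Theorem XI.7]{RS}. It states that if $A,B$ are self-adjoint, $J$ is bounded and $AJ-JB$ is of trace class, then $e^{itA}Je^{-itB}f$ converges as $t\to+\infty$ for every $f$ in the absolutely continuous subspace of $B$.

\begin{lemma}\label{lem:sing}
Let $B$ be a self-adjoint operator in a closed subspace $E$ of $L^2_+$. Let $J$ be a bounded operator on $E$ that commutes with $B$ and maps $D(B)$ into $D(G)$. Assume that $GJ-JB$ extends to a trace class operator and that $I\circ J$ is bounded. Then $J$ vanishes on the absolutely continuous subspace of $B$.
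\end{lemma}

\begin{proof}
Put $J'=(x+i)^{-1}J$, with values in $L^2(\R)$. By \eqref{Gz},
\[ R:=xJ'-J'B=\frac1{x+i}\Big(GJ-JB-\frac{I\circ J}{2\pi i}\Big) \]
is of trace class. Let $f$ be absolutely continuous for $B$. By Pearson's theorem, $e^{itx}J'e^{-itB}f$ converges in $L^2(\R)$ as $t\to+\infty$. Its Fourier transform is supported in $[t,\infty)$, so the limit is $0$. If moreover $f\in D(B)$, then
\[ Je^{-itB}f=J'e^{-itB}(B+i)f+Re^{-itB}f\longrightarrow0, \]
because $R$ is compact and $e^{-itB}f\rightharpoonup0$. The left side has constant norm $\|Jf\|$, so $Jf=0$.
\end{proof}

We apply the lemma with $B=M$ and $J=\chi(|H|)$. Here $GJ-JM=KJ$, and $I\circ J$ is bounded by \eqref{Iloc}. It follows that $M$ has no absolutely continuous spectrum. Hence \emph{the measure of every $u\in\D_\phi$ is admissible}.

\section{Solution of the inverse spectral problem}

\begin{lemma}\label{lem:key}
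Let $\mu$ be a finite positive measure on $(0,\Lambda]\times\R$, let $z\in\C_+$, and let $\kappa\in\{0,1\}$. Suppose that $e\in L^1(\mu)$ solves \eqref{GLM} with right side $\kappa$. Then
\begin{equation}\label{key}
2\Im z\int\ld^2|e|^2d\mu+\Big|\int e\,d\mu\Big|^2=2\kappa\Re\int ae\,d\mu .
\end{equation}
In particular, \eqref{GLM} has at most one solution in $L^1(\mu)$.
\end{lemma}

\begin{proof}
Let $n(\ld)$ equal $0$ for $\ld\leq\eta$ and $1$ for $\ld\geq2\eta$, and be affine in between. By the equation, $(z-\gamma)e$ is bounded on $\{\ld\geq\eta\}$. We multiply the equation by $2n\,\cj{ae}$, integrate, and take the real part. With $b(\ld,\ld')=\cj{a(\ld)}C(\ld,\ld')$, this gives
\[
2\Im z\int n\ld^2|e|^2d\mu+\iint q(\ld,\ld')\,\cj{e(\ld,\gamma)}\,e(\ld',\gamma')\,d\mu\,d\mu
=2\kappa\Re\int nae\,d\mu,
\]
where, by \eqref{Cid},
\[
q(\ld,\ld')=n(\ld)b(\ld,\ld')+n(\ld')\cj{b(\ld',\ld)}=n(\ld')+\big(n(\ld)-n(\ld')\big)b(\ld,\ld').
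\]
Since $|b|\leq\ld/|\ld-\ld'|$, the last term has modulus at most $4$ when $\ld\leq4\eta$. When $\ld>4\eta$, it vanishes unless $\ld'<2\eta$, and then its modulus is at most $2$. So $|q|\leq5$, and $q\to1$ pointwise as $\eta\to0$. Dominated and monotone convergence give \eqref{key}.

The difference of two solutions satisfies \eqref{key} with $\kappa=0$, so it vanishes.
\end{proof}

We next treat finitely supported measures. This case is known \cite{P2,GP1}. We include a proof in our variables, by the realization method of \cite{Ober,MPT}.

\begin{lemma}\label{lem:finite}
Every finitely supported positive measure $\mu$ on $(0,\infty)\times\R$ is the measure of a rational function in $\D_\phi$.
\end{lemma}

\begin{proof}
On $L^2(\mu)$, with the product $\langle F,F'\rangle=2\pi\int F\cj{F'}d\mu$, define
\[
\mathsf GF=\gamma F-i\int C(\ld,\ld')\frac{F(\ld',\gamma')}{a(\ld')}d\mu(\ld',\gamma'),\qquad
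\mathsf HF=a\cj F,\qquad\mathsf I(F)=\langle F,\mathsf g\rangle,
\]
where $\mathsf g=1/\cj a$. Note that $\mathsf H\mathsf g=1$. By \eqref{Cid2}, the pair $(\mathsf G,\mathsf I)$ satisfies \eqref{green}. The forms $\langle\mathsf HF,F'\rangle$ and $\langle\mathsf G\mathsf HF,F'\rangle$ are symmetric in $(F,F')$, so that $\mathsf G\mathsf H=\mathsf H\mathsf G^*$.

We claim that $\mathsf G$ has no real eigenvalue $x$. On $\ker(\mathsf G-x)$, relation \eqref{green} gives $\mathsf I=0$, and then $\mathsf G^*=x$. So this kernel is invariant under $\mathsf H$. If it is nontrivial, it contains an eigenvector $F$ of $\mathsf H^2$, which is supported on one line $\ld=\ld_0$. Then $\mathsf I(F)=0$ means $\int F\,d\mu=0$, and $\mathsf GF=xF$ reduces to $\gamma F=xF$. So $F$ is supported at one point and has integral zero, a contradiction.

By \eqref{green}, the eigenvalues of $\mathsf G$ therefore lie in the open lower half-plane, and
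\[
\frac d{d\xi}\|e^{-i\xi\mathsf G}F\|^2=-\frac1{2\pi}\big|\mathsf I(e^{-i\xi\mathsf G}F)\big|^2 .
\]
Hence $\widehat{VF}(\xi)=\mathsf I(e^{-i\xi\mathsf G}F)$, $\xi>0$, defines an isometry $V$ into $L^2_+$. Its values are rational functions, and $GV=V\mathsf G$. Put $u=V1$. Then
\[
\hat u(\xi+\zeta)=\mathsf I\big(e^{-i\xi\mathsf G}\,\mathsf H\,e^{i\zeta\mathsf G^*}\mathsf g\big),\qquad
V^*f=\frac1{2\pi}\int_0^\infty\hat f(\zeta)\,e^{i\zeta\mathsf G^*}\mathsf g\,d\zeta,
\]
and these two formulas show that $H_u=V\mathsf HV^*$. Consequently $H_uu=Va=a(|H_u|)u$. Comparing $\mathsf G$ with \eqref{defK}, we get $MVF=V(\gamma F)$. So $u\in\D_\phi$, and its measure is $\mu$.
\end{proof}

In the following lemma, part of the mass may escape to $\gamma=\pm\infty$. This will be needed in Section 5.

\begin{lemma}\label{lem:conv}
Let $u^n\in\D_{\phi_n}$ be bounded in $L^2$, with measures $\mu_n$ supported in $(0,\Lambda]\times\R$. Assume that $\phi_n\to\phi$ in $C^\infty_{\rm loc}(0,\infty)$, that $\mu_n\to\mu$ against functions in $C_c((0,\infty)\times\R)$, and that
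\begin{equation}\label{tight}
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \mu_n(\{\ld\leq\eta\})=0 .
\end{equation}
Then, for every $z\in\C_+$, equation \eqref{GLM} for $(\phi,\mu)$ has a solution $e_z$ with $\int|e_z|^2d\mu\leq(2\Im z)^{-1}$. For every bounded continuous function $g$ on $(0,\Lambda]$, the sequence $g(|H_{u^n}|)u^n$ converges weakly in $L^2_+$ to the function $z\mapsto\int ge_z\,d\mu$.
\end{lemma}

\begin{proof}
Fix $z$. By Proposition \ref{prop:direct}, the function \eqref{ez} attached to $u^n$ is
\[
e^n(\ld,\gamma)=\frac{i\,p_n(\ld)}{a_n(\ld)(z-\gamma)},\qquad
p_n(\ld)=1-\int C_n(\ld,\cdot)\,e^n\,d\mu_n,
\]
where $a_n$ and $C_n$ correspond to $\phi_n$. By \eqref{ez}, $\int|e^n|d\mu_n$ is bounded. For a compact set $Q\subset(0,\infty)$, we have $C_n\to C$ uniformly on $Q\times(0,\Lambda]$, and $\partial_\ld C_n$ is uniformly bounded there. Along a subsequence, $p_n$ therefore converges locally uniformly to some $p$.

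Then $e^n\to e:=ip/(a(z-\gamma))$ uniformly on $Q\times\R$, and on this set $e\to0$ as $|\gamma|\to\infty$. It follows that $\int|e|^2d\mu\leq(2\Im z)^{-1}$, and that
\[ \int ge^n\,d\mu_n\longrightarrow\int ge\,d\mu \]
for continuous $g$ vanishing near $\ld=0$. By \eqref{tight} and the Cauchy--Schwarz inequality, this extends to all bounded continuous $g$. Taking $g=C(\ld,\cdot)$, we see that $e$ solves \eqref{GLM}. By Lemma \ref{lem:key}, it does not depend on the subsequence.

The bounded sequence $g(|H_{u^n}|)u^n$ thus converges at every point of $\C_+$, hence weakly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section 2 and Lemma \ref{lem:key}, only surjectivity remains to be proved. Let $\mu$ be admissible and supported in $(0,\Lambda]\times\R$. Choose finitely supported measures $\mu_n$ on this set, with the same mass as $\mu$, that converge to $\mu$ against bounded continuous functions. Let $u^n\in\D_\phi$ be given by Lemma \ref{lem:finite}. Lemma \ref{lem:conv} applies. In particular the functions
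\[ u(z)=\int e_z\,d\mu,\qquad h(z)=\int ae_z\,d\mu \]
belong to $L^2_+$, and $u^n\rightharpoonup u$. With $z=x+iy$, we write
\[
e_z=\frac{i\,p(\ld,z)}{a(\ld)(z-\gamma)},\qquad p(\ld,z)=1-\int C(\ld,\cdot)\,e_z\,d\mu .
\]
Identity \eqref{key} becomes
\begin{equation}\label{key2}
2\Re h(z)-|u(z)|^2=2y\int\ld^2|e_z|^2d\mu=2\int\frac{y\,|p(\ld,z)|^2}{|z-\gamma|^2}\,d\mu .
\end{equation}

We first let $y\to0$. The region $\{\ld<\eta\}$ contributes at most $\eta^2$ to the middle term of \eqref{key2}. For $\ld\in[\eta,\Lambda]$ we use \eqref{series}. By Lemma \ref{lem:conv}, each function $z\mapsto\int g_me_z\,d\mu$ is in $L^2_+$, with norm $O(\|g_m\|_\infty)$. The Hardy--Littlewood maximal theorem then gives
\[ \sup_{y>0}\ \sup_{\eta\leq\ld\leq\Lambda}|p(\ld,x+iy)|<\infty\qquad\text{for a.e. }x . \]
The Poisson integral of a singular measure tends to $0$ almost everywhere. Since $\mu$ is admissible, the contribution of $\{\ld\geq\eta\}$ to \eqref{key2} tends to $0$ for almost every $x$. As $\eta$ is arbitrary, $2\Re h=|u|^2$ almost everywhere on $\R$.

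Next we take $z=iy$ and let $y\to\infty$. Since $h\in L^2_+$, the Poisson formula gives
\[ 2\pi y\Re h(iy)=\int\frac{y^2}{x^2+y^2}|u(x)|^2dx\leq\|u\|^2 . \]
Moreover $\int|e_{iy}|d\mu=O(y^{-1/2})$, so $p(\ld,iy)\to1$ locally uniformly in $\ld$. By \eqref{key2} and Fatou's lemma,
\[
\|u\|^2\geq\liminf_{y\to\infty}\,2\pi\int\frac{y^2|p(\ld,iy)|^2}{\gamma^2+y^2}d\mu\geq2\pi\int d\mu=\|u^n\|^2 .
\]
Therefore $u^n\to u$ strongly in $L^2$.

It follows that $H_{u^n}f\to H_uf$ for $f\in L^2_+\cap L^\infty$. Since $\|H_{u^n}\|\leq\Lambda$, the operator $H_u$ is bounded and $H_{u^n}\to H_u$ strongly. Hence $g(|H_{u^n}|)\to g(|H_u|)$ strongly for all $g\in C([0,\Lambda])$. Taking $g=a$, we obtain $u\in\D_\phi$.

It remains to identify the measure $\tilde\mu$ of $u$. Let $\tilde e_z$ be the corresponding function \eqref{ez}. By the above and Lemma \ref{lem:conv},
\[ \int g(\ld)\,\tilde e_z\,d\tilde\mu=\int g(\ld)\,e_z\,d\mu,\qquad g\in C([0,\Lambda]). \]
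Taking $g=C(\ld,\cdot)$ shows that $\tilde e_z$ and $e_z$ are built from the same function $p$. Now take $g=g_0a/p(\cdot,iy)$, with $g_0\in C_c(0,\infty)$ real and $y$ large. We find
\[ \int\frac{g_0(\ld)}{iy-\gamma}\,d(\tilde\mu-\mu)=0\qquad\text{for all large }y . \]
A finite real measure on $\R$ is determined by these values of its Cauchy transform. Since $g_0$ is arbitrary, $\tilde\mu=\mu$.
\end{proof}

The argument gave strong convergence of the approximations. We record this in the following form, which is immediate from Lemma \ref{lem:conv} and the formula for $\|u\|$.

\begin{corollary}\label{cor:cont}
Let $u^n,u\in\D_\phi$ have measures $\mu_n,\mu$ supported in $(0,\Lambda]\times\R$. If $\mu_n\to\mu$ against bounded continuous functions, then $u^n\to u$ in $L^2$.
\end{corollary}

\section{Evolution of the spectral data}

Let $u_0$ be rational, and put $H=H_{u_0}$ and $W(t)=e^{itH^2/2}$. The Lax pair provides unitary operators $U(t)$ on $L^2_+$ such that
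\begin{gather}
U^*H_{u(t)}U=H,\qquad U^*u(t)=W^*u_0,\label{lax1}\\
U^*GU=W\Big(G+\frac1{2\pi}\int_0^t\big(\cdot,e^{-isH^2}u_0\big)e^{-isH^2}u_0\,ds\Big)W^* .\label{lax2}
\end{gather}
These identities go back to \cite{P2}, and are proved in this form in \cite[Section 2]{GP2}.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Suppose first that $\mu$ has finite support. Since $H$ is antilinear,
\[ HW^*u_0=Wa(|H|)u_0=e^{itH^2}a(|H|)\,W^*u_0 . \]
By \eqref{lax1}, this says that $u(t)\in\D_{\phi_t}$.

Let $P_j$ be the eigenprojections of $|H|$ on $\Hc_{u_0}$, and let $u_j=P_ju_0$. As $M$ commutes with $|H|$, we have $M=\sum_jP_j(G-K)P_j$. From \eqref{defK},
\begin{equation}\label{Kdiag}
P_jKP_j=\frac1{2\pi}\Big(\frac{\phi'(\ld_j)}{2\ld_j}-\frac i{2\ld_j^2}\Big)(\cdot,u_j)u_j .
\end{equation}
Let $K(t)$ and $M(t)$ be the operators attached to $u(t)$ and $\phi_t$. By \eqref{lax1} and \eqref{Kdiag},
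\[ P_jU^*K(t)UP_j=P_jKP_j+\frac t{2\pi}(\cdot,u_j)u_j . \]
By \eqref{lax2}, $P_jU^*GUP_j$ differs from $P_jGP_j$ by the same rank one operator. Hence $U^*M(t)U=M$. Since $W$ is a unitary function of $|H|$, the measure of $u(t)$ is $\mu$.

In general, approximate $\mu$ by finitely supported measures as in Section 3. Apply Corollary \ref{cor:cont} in $\D_\phi$ and in $\D_{\phi_t}$, and use the continuity of the flow map on $L^2_+$.
\end{proof}

\section{Action-angle coordinates in the energy space}

Let $u\in\Sc_N$, and use a standard phase for $u$. By Theorem \ref{thm:main}, the measure of $u$ has exactly one atom on each line $\ld=\ld_j$. In particular $u_j\neq0$, so the coordinates \eqref{coord} are well defined. Formula \eqref{Kdiag} holds for every eigenvalue, and here $\phi'(\ld_j)=0$. It shows that
\begin{equation}\label{atoms}
\mu=\sum_{j\leq N}c_j\,\delta_{(\ld_j,\gamma_j)} .
\end{equation}
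A standard phase depends only on the $\ld_j$ and on real representatives of the $\theta_j$. So, by Theorem \ref{thm:main} and \eqref{HS}, \emph{the coordinates define a bijection from $\Sc_N$ onto $\Omega_N$}.

For a general phase, \eqref{Kdiag} places the $j$-th atom at $\gamma=\gamma_j-c_j\phi'(\ld_j)/(2\ld_j)$. Hence \emph{Theorem \ref{thm:flow} gives \eqref{linear}}. Note also that replacing $u$ by $u(\cdot+x_0)$ subtracts $x_0$ from every $\gamma_j$ and leaves the other coordinates unchanged.

We turn to continuity. Fix the actions $(c_j,\ld_j)_{j\leq N}$ of an element of $\Sc_N$.

\begin{definition}
A sequence $u^n\in H^{1/2}_+$ has \emph{limiting actions} $(c,\ld)$ if the following two conditions hold.
\begin{enumerate}
\item The eigenvalues of $|H_{u^n}|$, listed in decreasing order with multiplicity, converge in $\ell^2$ to $(\ld_j)$. Finite sequences are completed by zeros.
\item $c_j(u^n)\to c_j$ for each $j\leq N$, and $\|u^n\|^2\to2\pi\sum_jc_j$.
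\end{enumerate}
\end{definition}

By (1), for each $j\leq N$ the $j$-th eigenvalue is simple when $n$ is large. So $u^n_j$ and the $j$-th coordinates of $u^n$ are then defined, and the corresponding atom is as in \eqref{atoms}.

Conditions (1) and (2) only involve conserved quantities. They hold whenever $\|u^n-w^n\|_{H^{1/2}}\to0$ for some $w^n\in\Sc_N$ with actions $(c,\ld)$. Indeed, singular values are $1$-Lipschitz from the Hilbert--Schmidt class to $\ell^2$, which gives (1) by \eqref{HS}. The spectral gaps of $|H_{w^n}|$ do not depend on $n$. So the difference of the $j$-th eigenprojections tends to $0$ in norm, which gives (2).

\begin{lemma}\label{lem:split}
Let $u^n$ have limiting actions $(c,\ld)$. Assume that $\theta_k(u^n)\to\theta_k$ and $\gamma_k(u^n)\to\gamma_k\in[-\infty,\infty]$ for every $k\leq N$. Let $\mathcal J=\{k:|\gamma_k|<\infty\}$, and let $w$ be the function with coordinates $(c_k,\ld_k,\theta_k,\gamma_k)_{k\in\mathcal J}$. Then, for $j\in\mathcal J$, the sequence $u^n_j$ converges in $L^2$ to the projection of $w$ on $\ker(|H_w|-\ld_j)$.
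\end{lemma}

\begin{proof}
Choose convergent real representatives of the angles. The standard phases of $u^n$ then converge in $C^\infty_{\rm loc}(0,\infty)$ to a phase $\phi$ with $\phi(\ld_k)=\theta_k$ and $\phi'(\ld_k)=0$. (If $N<\infty$, the additional steps lie in intervals that shrink to $0$.) The measures of $u^n$ converge, against compactly supported functions, to $\sum_{k\in\mathcal J}c_k\delta_{(\ld_k,\gamma_k)}$. This is the measure of $w\in\D_\phi$. Condition \eqref{tight} follows from (2).

Apply Lemma \ref{lem:conv} with a function $g$ that equals $1$ near $\ld_j$ and is supported close to $\ld_j$. This gives weak convergence. The norms converge as well, since $c_j(u^n)\to c_j$.
\end{proof}

The next lemma says that the inverse transform is continuous uniformly in the positions.

\begin{lemma}\label{lem:unif}
Let $u^n$ and $v^n$ have the same limiting actions. Assume that, for every $k\leq N$,
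\[ \theta_k(u^n)-\theta_k(v^n)\to0,\qquad\gamma_k(u^n)-\gamma_k(v^n)\to0 . \]
Then $\|u^n-v^n\|_{H^{1/2}}\to0$.
\end{lemma}

\begin{proof}
We first show that $\|u^n_j-v^n_j\|\to0$ for fixed $j$. Translating both functions, we may assume that $\gamma_j(u^n)=0$. Any subsequence has a further subsequence along which all the $\theta_k(u^n)$ converge in $\T$ and all the $\gamma_k(u^n)$ converge in $[-\infty,\infty]$. The coordinates of $v^n$ have the same limits. By Lemma \ref{lem:split}, $u^n_j$ and $v^n_j$ then have the same limit in $L^2$.

If $\ld_j$ is a simple eigenvalue of $|H_u|$, with eigenprojection $P_j$, then
\begin{equation}\label{rankone}
P_jH_uf=\frac{a_j}{2\pi c_j}(u_j,f)\,u_j .
\end{equation}
Hence the difference between the $j$-th parts of $H_{u^n}$ and $H_{v^n}$ tends to $0$ in Hilbert--Schmidt norm. We apply this for $j\leq J$, and we bound the remaining parts by means of (1) and (2). With \eqref{HS}, we get
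\[ \limsup_{n\to\infty}\|u^n-v^n\|^2_{H^{1/2}}\leq8\pi\sum_{j>J}(c_j+\ld_j^2) \]
for every finite $J\leq N$. The right side tends to $0$ as $J$ increases to $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aa}]
Bijectivity and \eqref{linear} were proved above. Lemma \ref{lem:unif}, with a constant sequence $v^n$, shows that the inverse map is continuous.

Conversely, let $u^n\to u$ in $\Sc_N$. Then the actions converge in $\ell^1\times\ell^2$, and $u^n_j\to u_j$ in $L^2$. Hence $a_j(u^n)\to a_j(u)$, and both $I(u_j^n)$ and the last term of \eqref{Guj} converge. Evaluate \eqref{Guj} at a point of $\C_+$ where $u_j\neq0$, and use \eqref{Gz}. This shows that $\gamma_j(u^n)\to\gamma_j(u)$.

To prove \eqref{uniform}, apply Lemma \ref{lem:unif} to $u(t_n)$ and $u^{(n)}(t_n)$, for an arbitrary sequence of times $t_n$.

Finally, $\Sc_\infty$ is the intersection over $J$ of the open sets on which the first $J+1$ singular values of $H_u$ are distinct. Each of these sets is dense. Indeed, rational functions of degree at least $J$ are dense in $H^{1/2}_+$, and $\Sc_N$ is dense among the rational functions of degree $N$ \cite{P2}. Baire's theorem concludes the proof.
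\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $v^n$ be solutions such that $\operatorname{dist}_{H^{1/2}}(v^n(0),TC(u_0))\to0$, and let $t_n\in\R$. The limiting actions of the sequence $v^n(0)$ are the actions of $u_0$. By conservation, the same is true of $v^n(t_n)$.

Choose $u^n\in TC(u_0)$ with the same $\theta_k$ and $\gamma_k$ as $v^n(t_n)$, for all $k\leq N$ such that the first $k$ eigenvalues of $|H_{v^n(t_n)}|$ are positive and simple. This is possible by Theorem \ref{thm:aa}. Lemma \ref{lem:unif} gives $\|v^n(t_n)-u^n\|_{H^{1/2}}\to0$, which proves the theorem.
\end{proof}

\section{Classification of the asymptotic states}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
Let $s_\ell$ be the speed of $B_\ell$.

\emph{Existence.} Assume that no positive eigenvalue is shared. By \eqref{HS} and the summability assumption, the coordinates of all the $B_\ell(0)$, ordered by decreasing $\ld$, form a point of some $\Omega_N$. Let $u$ be the solution with these initial coordinates.

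Fix an index $j$ that comes from $B_\ell$, and let $f_j(t)$ be the corresponding spectral component of $B_\ell(t)$. The positions of $u(t,\cdot+s_\ell t)$ are $\gamma_k+(c_k-s_\ell)t$. They are constant if $k$ comes from $B_\ell$, and they go to infinity otherwise. Take a sequence $t_n\to\pm\infty$ along which all the angles converge, and apply Lemma \ref{lem:split} to $u(t_n,\cdot+s_\ell t_n)$ and to $B_\ell(t_n,\cdot+s_\ell t_n)$. The two limits coincide. Every sequence of times tending to $\pm\infty$ has such a subsequence, so
\begin{equation}\label{component}
\lim_{t\to\pm\infty}\|u_j(t)-f_j(t)\|=0 .
\end{equation}
By \eqref{rankone} and \eqref{HS}, it follows that
\[
\lim_{t\to\pm\infty}\Big\|u(t)-\sum_{\ell\leq L}B_\ell(t)\Big\|^2_{H^{1/2}}=\sum_{\ell>L}\|B_\ell\|^2_{H^{1/2}} .
\]
So $u$ is asymptotic to the train at both ends.

Every solution in $\Sc_N$ arises in this way. It suffices to group the indices according to the value of $c_j$. Each group is finite because $c\in\ell^1$.

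\emph{Necessity.} Let $u$ be any solution in $H^{1/2}_+$ that is asymptotic at $+\infty$ to a train. List the spectral components of all the breathers as $f_k(t)$, with eigenvalues $\ld_k$ and speeds $c_k$. Each orbit $\{f_k(t,\cdot+c_kt)\}_{t\in\R}$ is precompact in $L^2$. Hence the $f_k(t)$ are pairwise orthogonal in the limit $t\to+\infty$.

By \eqref{HS}, for large $L$ and then large $t$, the operator $H_{u(t)}$ is close in Hilbert--Schmidt norm to the sum of the rank one operators \eqref{rankone} attached to $B_1,\dots,B_L$. The singular values of $H_{u(t)}$ do not depend on $t$. So its positive singular values, counted with multiplicity, are the $\ld_k$, and $(H_{u(t)}^2-\ld_k^2)f_k(t)\to0$. Let $\ld$ be one of these values, and let $w(t)$ be the projection of $u(t)$ on its eigenspace. Then
\begin{equation}\label{cluster}
w(t)-\sum_{k:\,\ld_k=\ld}f_k(t)\to0\ \text{ in }L^2,\qquad
c:=\frac{\|w(t)\|^2}{2\pi}=\sum_{k:\,\ld_k=\ld}c_k .
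\end{equation}

We claim that $w(t)$ stays near the point $ct$. Use a standard phase $\phi$ for $u(0)$, and write $Gw=M(t)w+K(t)w$ with the phase $\phi_t$. By Theorem \ref{thm:flow}, $\|M(t)w\|$ is constant. By \eqref{Kdiag}, the part of $K(t)w$ in the eigenspace is $(ct-ic/(2\ld^2))w$. The remaining part is bounded in $L^2$, by the inequality in \eqref{Cid}. Also $|I(w)|=2\pi c/\ld$, by \eqref{Iloc}. Formula \eqref{Gz} now shows that $(z-ct)\,w(t,z)$ is bounded, uniformly in $t$, on each horizontal line in $\C_+$.

Suppose that the sum in \eqref{cluster} has more than one term, and let $k$ be one of its indices. Then $c_k<c$, so that $w(t,\cdot+c_kt)\rightharpoonup0$. By precompactness, $(w(t),f_k(t))\to0$. This contradicts \eqref{cluster}. Hence the $\ld_k$ are pairwise distinct.

\emph{Uniqueness.} We have just shown that $u$ lies in some $\Sc_N$ and has the actions $(c_k,\ld_k)$. Let $\tilde B_\ell$ be the breather formed from the coordinates of $u$ with speed $s_\ell$. By \eqref{component} and \eqref{cluster}, $\|B_\ell(t)-\tilde B_\ell(t)\|\to0$ as $t\to+\infty$. This norm is a quasi-periodic function of $t$, so it vanishes identically. Thus all the coordinates of $u$ are determined by the train.
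\end{proof}

\begin{remark}\label{rem:unstable}
Take $\phi=0$ and
\[ \mu_n=\tfrac c3\,\delta_{(\ld+1/n,\,0)}+\tfrac{2c}3\,\delta_{(\ld,0)} . \]
By Corollary \ref{cor:cont}, the corresponding data converge in $L^2$ to the soliton with measure $c\,\delta_{(\ld,0)}$. They are bounded in $H^{1/2}$, so they converge in $H^s$ for $0\leq s<1/2$. By Theorem \ref{thm:scat}, each of them splits into two solitons that move apart and carry one third and two thirds of the mass. So Theorem \ref{thm:stab} fails below the energy space.
\end{remark}

\section{Decay at infinity and oscillating phases}

Let the $\ld_j$ be simple isolated eigenvalues of $|H_u|$ such that $u=\sum u_j$ and $u_j\ne0$, and put $e_j=u_j/\|u_j\|$. By \eqref{Guj}, the matrix $A_{jk}=(GH_ue_j,e_k)=a_j(Ge_j,e_k)$ is
\begin{equation}\label{matrix}
A_{jj}=a_j\Big(\gamma_j-\frac{ic_j}{2\ld_j^2}\Big),\qquad
A_{jk}=-i\sqrt{c_jc_k}\ \frac{a_j-a_k}{\ld_j^2-\ld_k^2}\quad(j\neq k).
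\end{equation}

\begin{proposition}\label{prop:decay}
Let $u\in\Sc_\infty$. Then $xu\in BMO$ if and only if $(A_{jk})$ is bounded on $\ell^2$. Moreover,
\[ \|xu\|^2_{\dot H^{1/2}}=2\pi\sum_{j,k}|A_{jk}|^2, \]
where both sides may be infinite.
\end{proposition}

\begin{proof}
If $\hat f\in C_c^\infty(0,\infty)$, then $GH_uf=H_u(xf)=H_{xu}f$. The operator $GH_u$ is closed, so it is bounded and everywhere defined as soon as it is bounded on one dense subspace. We apply this to the space of such $f$, and to the span of $\ker H_u$ and the $e_j$. It follows that $H_{xu}$ is bounded exactly when the matrix is, and that the two have the same Hilbert--Schmidt norm.

By the theorems of Nehari and Fefferman \cite{Peller}, $H_{xu}$ is bounded exactly when $xu$ is the sum of a $BMO$ function and a polynomial. This polynomial must be constant, since $u\in L^2$. The last formula is the computation \eqref{HS} for the symbol $xu$.
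\end{proof}

Finally, we show that the phase cannot be an arbitrary measurable function. The measure \eqref{atoms} formed from the data below is admissible, but no continuous phase takes the values $\theta_j$ modulo $2\pi$.

\begin{proposition}\label{prop:sharp}
There is no $u\in L^2_+$, with $H_u$ bounded, such that the numbers $\ld_j^2=1+4^{-j}$, $j\geq1$, are simple isolated eigenvalues of $H_u^2$, $u=\sum_ju_j$, and
\[ c_j=4^{-j},\qquad\theta_j=j\pi,\qquad\gamma_j=0 . \]
\end{proposition}

\begin{proof}
Suppose that $u$ exists, and let $E$ be the closed span of the $e_j$. Since $\ld_k/\ld_j=1+O(|\ld_j^2-\ld_k^2|)$, formula \eqref{matrix} gives
\[
(Ge_j,e_k)=\tau_{k-j}+O(2^{-j-k}),\qquad
\tau_0=0,\quad\tau_m=\frac{i((-1)^m-1)}{2^m-2^{-m}}\quad(m\neq0).
\]
As $G$ is closed, $E\subset D(G)$. On $E$, the operator $G$ is the sum of a trace class operator and the bounded self-adjoint Toeplitz matrix $B=(\tau_{k-j})$. The functional $I$ is bounded on $E$, because $|I(e_j)|^2\leq2\pi c_j$.

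Lemma \ref{lem:sing}, with $J$ equal to the identity, shows that $B$ has no absolutely continuous spectrum. But a bounded self-adjoint Toeplitz matrix that is not a multiple of the identity is purely absolutely continuous \cite{Ros}. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{GG1} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

\bibitem{GG2} P. G\'erard, S. Grellier, \emph{Invariant tori for the cubic Szeg\H{o} equation}, Invent. Math. 187 (2012), 707--754.

\bibitem{GG3} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GG4} P. G\'erard, S. Grellier, \emph{Soliton and breather resolution for the cubic Szeg\H{o} flow on the line}, arXiv:2606.20775.

\bibitem{GP1} P. G\'erard, A. Pushnitski, \emph{An inverse problem for Hankel operators and turbulent solutions of the cubic Szeg\H{o} equation on the line}, J. Eur. Math. Soc.; arXiv:2202.03783.

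\bibitem{GP2} P. G\'erard, A. Pushnitski, \emph{The cubic Szeg\H{o} equation on the real line: explicit formula and well-posedness on the Hardy class}, Comm. Math. Phys. 405 (2024), 167.

\bibitem{GPT} P. G\'erard, A. Pushnitski, S. Treil, \emph{An inverse spectral problem for non-compact Hankel operators with simple spectrum}, J. Anal. Math. (2024).

\bibitem{GCP} K. Glover, R. F. Curtain, J. R. Partington, \emph{Realisation and approximation of linear infinite-dimensional systems with error bounds}, SIAM J. Control Optim. 26 (1988), 863--898.

\bibitem{MPT} A. V. Megretskii, V. V. Peller, S. R. Treil, \emph{The inverse spectral problem for self-adjoint Hankel operators}, Acta Math. 174 (1995), 241--309.

\bibitem{Ober} R. Ober, \emph{A note on a system theoretic approach to a conjecture by Peller--Khrushchev}, Systems Control Lett. 8 (1987), 303--306.

\bibitem{Peller} V. V. Peller, \emph{Hankel operators and their applications}, Springer, New York, 2003.

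\bibitem{P1} O. Pocovnicu, \emph{Traveling waves for the cubic Szeg\H{o} equation on the real line}, Anal. PDE 4 (2011), 379--404.

\bibitem{P2} O. Pocovnicu, \emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications}, Discrete Contin. Dyn. Syst. 31 (2011), 607--649.

\bibitem{PT} A. Pushnitski, S. Treil, \emph{Inverse spectral problems for positive Hankel operators}, preprint (2025).

\bibitem{RS} M. Reed, B. Simon, \emph{Methods of modern mathematical physics III: Scattering theory}, Academic Press, New York, 1979.

\bibitem{Ros} M. Rosenblum, \emph{The absolute continuity of Toeplitz's matrices}, Pacific J. Math. 10 (1960), 987--996.

\end{thebibliography}

\end{document}
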